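\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newcommand{\dist}{\operatorname{dist}}
\let\le\leqslant
\let\ge\geqslant
\let\epsilon\varepsilon

\title[Approximating circumference]{Approximating circumference within $n^{\epsilon}$ in deterministic polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A longest cycle of a graph is hard to find, and it has long been unclear how well one can be approximated.
Karger, Motwani and Ramkumar (1997) conjectured that, for some $\delta>0$, approximating a longest path in an undirected $n$-vertex graph within a factor $n^\delta$ is NP-hard.
We show that this is false unless $\mathrm P=\mathrm{NP}$: For every $\epsilon>0$, longest paths and longest cycles can be approximated within a factor $n^\epsilon$ in deterministic polynomial time.
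This improves on the ratio $n^{1-o(1)}$ due to Gabow and Nie (2008).
\end{abstract}

\maketitle

\section{Introduction}

The \emph{circumference} of a graph, the length of its longest cycle, is among the most basic NP-hard graph invariants.
Determining its approximability in undirected graphs is a long-standing problem; see~\cite{FGSS} for its history.
The best polynomial-time guarantee so far is the following.

\begin{theorem}[Gabow and Nie~\cite{GN}]\label{thm:GN}
In a graph of circumference $L$, a cycle of length $\exp(\Omega(\sqrt{\log L}))$ can be found in polynomial time.
\end{theorem}

On $n$-vertex graphs, this is an approximation ratio of $n^{1-o(1)}$.
Here we replace the exponent $1-o(1)$ with an arbitrarily small constant:

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a deterministic polynomial-time algorithm that, given an $n$-vertex graph and an edge lying on a cycle of length $L$, finds a cycle of length at least $L/n^\epsilon$ through that edge.
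Consequently, longest cycles and longest paths can be approximated within a factor $n^\epsilon$ in polynomial time.
\end{theorem}

In particular, we find a cycle of length $n^{1-\epsilon}$ in every Hamiltonian graph, where the previous bound was $n^{\Omega(1/\log\log n)}$, due to Feder and Motwani~\cite{FM}.
The ratio is close to best possible: For every $\epsilon>0$, a polynomial-time ratio of $2^{\log^{1-\epsilon}n}$ would place NP in quasi-polynomial time~\cite{KMR}.
It is essential that the graph be undirected, as even the ratio $n^{1-\epsilon}$ is NP-hard to achieve in digraphs~\cite{BHK}.
The exponent in our running time is a very large function of $\epsilon$, and Theorem~\ref{thm:main} does not supersede Theorem~\ref{thm:GN} when $L=n^{o(1)}$.

Our starting point is the theorem of Briański, Joret, Majewski, Micek, Seweryn and Sharma~\cite{BJMMSS} that the circumference of a $2$-connected graph is at least its treedepth, the least height of an elimination forest.
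This lower bound can be exponentially far from the truth, as cycles show.
We use the whole forest instead of its height.
We build an elimination forest from balanced separators that satisfy a toughness condition, and run a dynamic program over it.
Many partial solutions are combined through a single tough separator, and boundedly many are combined with the help of the disjoint paths algorithm.

Several ideas come from earlier work.
Recursion combined with cycles through specified vertices underlies Gabow's algorithm~\cite{G}.
Lemma~\ref{lem:tokens} is a weighted, algorithmic relative of a theorem of Bondy and Locke~\cite{BL}.
Merging cycles along paths supplied by Mader's theorem, as in Lemma~\ref{lem:cycles}, is done by Ma and Zhao~\cite{MZ}, following Segal and Verstraëte, under a condition close to our toughness.
Lemma~\ref{lem:marks}(b) and the nested separations in Lemma~\ref{lem:ladder} are standard devices from graph minor theory.

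We end the introduction with a complexity-theoretic consequence.
Karger, Motwani and Ramkumar~\cite{KMR} conjectured that for some $\delta>0$ it is NP-hard to approximate longest paths in undirected graphs within $n^\delta$.
By Theorem~\ref{thm:main}, their conjecture is false unless $\mathrm P=\mathrm{NP}$.

\section{Preliminaries}

Graphs may have parallel edges, \emph{disjoint} means vertex-disjoint, logarithms are binary, and weights are nonnegative and placed on edges.
We write $N(R)$ for the set of vertices outside $R$ with a neighbor in $R$, and $N[R]=R\cup N(R)$.
``We can find'' means in deterministic polynomial time, with the parameters declared fixed treated as constants.

A vertex set $Y$ \emph{separates} disjoint sets or subgraphs $A_1,\dots,A_k$ if it meets every path between two of them; it may intersect them.
It \emph{isolates} a family of paths if they lie in distinct components of $G-Y$, called their \emph{cells}.
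If $Y$ separates $k$ paths or cycles, then half of them have at most $2|Y|/k$ vertices in $Y$.
By \emph{trimming} we mean keeping such a half and replacing each by its heaviest subpath avoiding $Y$. The resulting paths are isolated by $Y$.

Let $F$ be a nonempty set of new edges with ends in $V(G)$.
An \emph{$F$-cycle} of $G$ is a cycle $C$ of $G+F$ containing $F$. Its \emph{length} is the number of its edges in $G$.
For $R\subseteq V(G)$, the \emph{strands} of $C$ in $R$ are the components of $(C-F)[R]$.
Let $F_R$ have one new edge for each stretch of $C$ between consecutive strands.
The strands and $F_R$ form an $F_R$-cycle of $G[R]$.
Conversely, any $F_R$-cycle of $G[R]$ can be \emph{substituted} into $C$: expanding its new edges yields an $F$-cycle that agrees with $C$ outside $R$.
We can substitute in several disjoint sets, one after another.

By the disjoint paths algorithm of Robertson and Seymour~\cite{RS}, if $|F|$ is bounded, then we can find an $F$-cycle containing a bounded number of given disjoint paths whenever one exists.
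In a loopless digraph we can find a vertex set that at least a quarter of the arcs leave; we call it a \emph{large cut}.
We use Mader's theorem in the following form.

\begin{lemma}\label{lem:mader}
Given $k$ disjoint vertex sets and an integer $b\ge1$, we can find either at most $bk$ vertices that separate at least $k/2$ of the sets, or at least $bk/8$ disjoint paths, each from one of the sets to another, with at most $b$ starting in each set.
\end{lemma}
\begin{proof}
For each set add a group of $b$ new vertices adjacent to all its elements.
Find a maximum family of disjoint paths between distinct groups~\cite{Lov}, say of size $p$.
By Mader's theorem~\cite{Mad}, some $2p$ vertices separate the groups, so we can find $4p$ such vertices~\cite{GVY}.
If $p<bk/8$, these contain fewer than $k/2$ whole groups, and they separate the sets belonging to the other groups.
\end{proof}

\section{The Proof}

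\subsection{The elimination forest}
A set $S\subseteq V(G)$ is \emph{tough} if, for all integers $t\ge1$ and $k\ge2$, every set separating $k$ disjoint subsets of $S$ of size $t^2$ has at least $tk/1000$ vertices.

\begin{lemma}\label{lem:tough}
In a connected graph $G$, we can find a tough set $S$ such that every component of $G-S$ has at most $|V(G)|/2$ vertices.
\end{lemma}
\begin{proof}
Start with $S=V(G)$.
A \emph{violation} is a set $Y$ separating $k\ge2$ disjoint subsets of $S$ of some size $t$, with $|Y|<tk/6$.
Dividing these subsets into two groups of at least $k/3$ gives a separation $(A,B)$ with $A\cap B=Y$ and more than $|Y|$ vertices of $S$ in each of $A\setminus B$ and $B\setminus A$.
If $|A|\le|B|$, then $(S\cap B)\cup Y$ is smaller than $S$ and satisfies the condition on components.
So it suffices, for each $t\le|S|$, to find a violation or to show that $S$ satisfies the definition of toughness for $t$.

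Given positive prices $p_v$ with sum $1$, give each edge $uv$ length $p_u+p_v$.
For $v\in S$, let $B_v$ consist of the $t$ vertices of $S$ nearest to $v$, and let $\rho_v$ be their largest distance from $v$.
Scan $S$ by increasing $\rho_v$, making $v$ a \emph{center} if all earlier centers are at distance more than $4\rho_v$.
For distinct centers, $\dist(c,c')\le2\dist(B_c,B_{c'})$.

Let $\phi(v)$ be the distance from $v$ to the union of the sets $B_c$ over all centers, and let $Y_x=\{v:|\phi(v)-x|\le p_v\}$.
Then $\int_0^\infty|Y_x|\,dx\le2$.
Join two centers if $\dist(B_c,B_{c'})\le2x$, and let $k(x)$ be the number of components of this graph.
On a path that starts in some $B_c$ and avoids $Y_x$, every vertex satisfies $\phi(v)+p_v<x$. Hence the sets $B_c$ nearest to consecutive vertices are equal or within distance $2x$.
Thus $Y_x$ separates $k(x)$ of these sets, and unless it is a violation, $k(x)-1\le6|Y_x|/t$.
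Only polynomially many $x$ need to be checked.
If none gives a violation, then Kruskal's algorithm connects the centers by a tree of length at most $2\cdot2\int_0^\infty(k(x)-1)\,dx\le48/t$.

The same argument for $t=1$ gives a violation or a closed walk of length at most $96$ through $S$, whence $\sum_v\rho_v\le96t$.
Put capacity $t$ on the tree of centers. For each $v\in S$, add capacity $1/t$ along a shortest path to a center.
The resulting capacities $z$ have the property that every edge cut with at least $t^2$ vertices of $S$ on each side has capacity at least $t$.
If $z(v)$ is the total capacity of the edges at $v$, then $\sum_vp_vz(v)\le48+4\cdot96=432$.

The multiplicative weights method~\cite{AHK}, run with this oracle for polynomially many rounds, finds a violation or an average $z$ of such capacities with $z(v)\le500$ for all $v$.
In the latter case, let $Y$ separate $k\ge2$ subsets of $S$ of size $t^2$.
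Enlarge each by the components of $G-Y$ that it meets.
The enlarged sets are disjoint, and every edge leaving one has an end in $Y$.
So $tk\le2\cdot500|Y|$.
\end{proof}

Apply Lemma~\ref{lem:tough} recursively to a connected graph $G$.
The root \emph{node} is $V(G)$.
Each node $D$ has a \emph{hub} $S_D$, tough in $G[D]$, and its children are the components of $G[D]-S_D$.
Every vertex of $N(D)$ lies in the hub of a proper ancestor of $D$.
The nodes of \emph{scale} $s$, meaning those with size in $(s/2,s]$, are pairwise disjoint.

\subsection{Merging paths and cycles}

\begin{lemma}\label{lem:tokens}
Let $x,y$ be joined by $s$ internally disjoint paths, and let $1\le j<s$.
Let $Q$ be a weighted path with no inner vertex in $\{x,y\}$, whose ends lie on every family of $s$ such paths.
Then we can find $j$ internally disjoint $x$--$y$ paths containing at least a fraction $1/(3s)$ of the weight of $Q$.
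\end{lemma}
\begin{proof}
By minimum-cost flow, choose $s$ such paths, the \emph{tracks}, with the fewest edges outside $Q$. Direct them from $x$ to $y$.
The edges of $Q$ off the tracks form \emph{rungs}, subpaths that meet the tracks exactly in their ends.
Number the rungs along $Q$, and keep the heavier of the two parity classes. The kept rungs are disjoint.

Contracting the kept rungs leaves an acyclic digraph.
Otherwise, there is a cycle $O$ alternating between rungs and consistently directed subpaths of tracks.
The symmetric difference of $O$ and the tracks again contains $s$ internally disjoint $x$--$y$ paths.
Since $O\not\subseteq Q$, these have fewer edges outside $Q$, a contradiction.

Place tokens at $x$ on $j$ uniformly random tracks, and process the kept rungs in topological order.
Whenever exactly one of the two tracks of a rung holds a token, advance this token to the rung and move it across.
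Finally advance all tokens to $y$.
The tokens trace internally disjoint paths, and the set of occupied tracks stays uniform.
So every track edge and every kept rung is used with probability at least $1/s$, and these carry at least half of the weight of $Q$.
A good initial placement is found by conditional expectations.
\end{proof}

Contracting $A$ and $B$ and taking $s=3$, $j=2$, we obtain the following.
\begin{itemize}
\item[$(*)$] If $A,B$ are disjoint subpaths of a weighted path and are joined by three disjoint paths, then we can find a cycle containing at least $1/9$ of the weight between $A$ and $B$.
\end{itemize}

In the next lemma there are two weightings, and the \emph{size} of a cycle is the smaller of its two weights.

\begin{lemma}\label{lem:cycles}
Fix $\gamma\in(0,1)$. There is $c>0$ such that, given disjoint cycles of size at least $1$ and of total size $r$, we can find $k\ge1$ disjoint cycles, each of size at least $c(r/k)^{1-\gamma}$, and at most $k/c$ vertices separating them.
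Here $k$ is at most the number of given cycles.
\end{lemma}
\begin{proof}
Let $k$ and $\Sigma$ be the current number of cycles and their total size, and let $\sigma=\Sigma/k$.
We repeatedly decrease $k$ without decreasing $\Sigma/k^\gamma$, which is initially at least $r^{1-\gamma}$.
Since $1-\gamma/k\ge(1-1/k)^\gamma$, we may lose size $\gamma\sigma$ when decreasing $k$ by one.
In particular, we may assume that every cycle has size more than $\gamma\sigma$.

Apply Lemma~\ref{lem:mader} to the cycles with a large constant $b$.
The first outcome finishes the proof.
In the second, stop each path at the first other cycle it meets, and delete the part before its last vertex on its own cycle. Call the results \emph{connectors}.

On each cycle, scale both weightings down so that their totals equal its size.
By deleting edges, cut the cycles into at most $5k/\gamma$ disjoint \emph{short} paths, on each of which the two weights sum to at most $\gamma\sigma/2$.
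If two connectors join the same two short paths, they merge two cycles at a loss of at most $\gamma\sigma$. Assume that this does not happen.

A large cut gives a set of cycles, the \emph{sources}, with at least $bk/32$ connectors from sources to other cycles.
At least $k/64$ sources start $b/64$ or more of these, and at most $k/128$ cycles have more than $640/\gamma$ short paths.
Hence at least $k/128$ sources have a short path starting $\Delta=\lfloor\gamma b/50000\rfloor$ of them. Keep just these $\Delta$ connectors for each such source.
Cut the short paths of non-sources further, so that each receives at most $\Delta$ connectors.
These paths, the sources and the connectors form a simple bipartite graph with maximum degree $\Delta$, at most $7k/\gamma$ vertices, and at least $\Delta k/128$ edges.

Let $\ell=\lceil(1024/\gamma)^{1/\gamma}\rceil$.
While more than $14\ell k/\gamma$ edges remain, there is a subgraph of minimum degree more than $2\ell$. Find in it a cycle of length more than $2\ell$ and remove its vertices.
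For large $b$, the removed cycles have at least $k/256$ vertices, half of them sources.
Lift them to disjoint cycles of $G$, going around each source the way that contains the complement of its chosen short path.
Each source contributes size at least $\gamma\sigma/2$.
We obtain at most $k/\ell$ cycles of total size at least $\gamma\Sigma/1024$, as required.
\end{proof}

\begin{lemma}\label{lem:paths}
Fix $\gamma\in(0,1)$. There is $c>0$ such that, given $r$ disjoint paths of weight $1$ whose edges weigh at most $c$, we can find $k$ disjoint paths or cycles, $1\le k\le r$, each of weight at least $c(r/k)^{1-\gamma}$, and at most $k/c$ vertices separating them.
They are cycles if $k<r$.
\end{lemma}
\begin{proof}
Let $B=1024$. Cut each path into $B$ \emph{blocks}, each consisting of three disjoint parts of weight at least $1/(4B)$.
Apply Lemma~\ref{lem:mader} to the $Br$ middle parts with $b=80$.
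In the first outcome, take $r$ separated middle parts.
In the second, we find disjoint cycles of weight $\Omega(1)$ each and $\Omega(r)$ in total, and then apply Lemma~\ref{lem:cycles} after scaling.

At least $Br/16$ middle parts start five or more of the new paths.
Stop each new path at its first vertex on a given path outside its own block.
Call a block \emph{closed} if three of its paths end on its own given path, on the same side of the block.
If at least $r/64$ given paths have a closed block, then $(*)$ gives the cycles.

Otherwise, at least $Br/32$ blocks have a path ending on another given path. Keep one per block, starting from its last vertex in the block.
Restrict to blocks in positions of one parity, and take a large cut.
This leaves $Br/256=4r$ connectors from \emph{source} paths to other given paths.
Cut the latter into subpaths receiving at most $B$ connectors each.
We obtain a bipartite multigraph with maximum degree at most $B$, at most $2r$ vertices, and $4r$ edges.
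Remove disjoint cycles until a forest remains.
They contain at least $r/B$ sources, and when they are lifted to $G$, each source contributes a whole block.
\end{proof}

Given a set $S$, the \emph{rank} of $X$ is the maximum number of disjoint $X$--$S$ paths. This is the rank function of a matroid on $V(G)$.
The rank of $X$ \emph{over} $U$ is the rank of $X\cup U$ minus that of $U$.

\begin{lemma}\label{lem:hub}
Fix $\gamma\in(0,1)$ and $b$. There is $c>0$ such that the following holds for all large $r$.
Let $G$ be obtained by deleting at most $b$ vertices from a graph in which $S$ is tough.
We are given disjoint connected vertex sets, the \emph{pieces}, and a list of paths and cycles, each inside a piece and with at least $\nu$ vertices.
Suppose that there are a union $C$ of at most $b$ disjoint paths, and $r$ pieces joined to $S$ by disjoint paths, such that each of these pieces contains a listed path lying on $C$ or a listed cycle sharing an edge with $C$.
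Then, without knowing $C$ or these $r$ pieces, we can find a cycle of length at least $c\nu r^{1-\gamma}$ and rank at least $cr^{1-\gamma}$.
\end{lemma}
\begin{proof}
We use the following consequence of toughness.
\begin{itemize}
\item[$(\dagger)$] For every $K$ there is $q$ such that, if $M$ is joined by $|M|$ disjoint paths to an independent set, then no $p\ge2$ disjoint $q$-subsets of $M$ are separated by $Kp$ vertices.
\end{itemize}
Indeed, the vertices of $M$ have walks to distinct vertices of $S$ that use each vertex at most twice.
In more than $p/2$ of the subsets, all but $4K$ walks avoid the separator. Their ends in $S$ are then separated, which is impossible for large $q$.

Choose constants $m\ll h$, and let $k=\lfloor c'r\rfloor$, where $c'>0$ is small in terms of $h$.
A \emph{candidate} is a subpath with at least $\nu/2$ vertices of a member of the list.
Cut each candidate with at least $2m$ vertices into $m$ disjoint, nearly equal \emph{segments}.

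\smallskip\noindent\emph{Candidates of high rank.}
Start with $M_0=\emptyset$.
While some candidate in an unused piece has $m$ segments all of rank at least $m$ over $M_0$, select it and declare its piece used. Then add one vertex from each of its segments to $M_0$, keeping $M_0$ independent.

Suppose that $k$ candidates are selected.
Spread weight $1/m$ evenly on each of their segments and apply Lemma~\ref{lem:paths}.
We get $p$ separated paths or cycles of weight at least $\sigma=\Omega((k/p)^{1-\gamma})$, where the constant is independent of $m$.
By Hall's theorem, we can choose $\lfloor\sigma m\rfloor$ vertices on each of them, all in distinct segments.
The segments join these vertices to $M_0$, so $(\dagger)$ forces $p=1$ when $m$ is large.
The result is a cycle of length $\Omega(\sigma\nu)$ and rank at least $\lfloor\sigma m\rfloor/2$, as desired.

So assume that fewer are selected, and thus $|M_0|<mk$.
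Call a subpath of a candidate \emph{light} if it has at least $\nu/(4m)$ vertices and rank at most $m$ over $M_0$.
Every candidate in an unused piece has a light subpath. For candidates with fewer than $2m$ vertices, a single vertex will do.

\smallskip\noindent\emph{Attaching tails.}
We construct disjoint paths $P_1,\dots,P_k$. Each $P_i$ is a light path extended at both ends by \emph{tails} of rank exactly $h$ over $U=M_0\cup P_1\cup\dots\cup P_{i-1}$.
Note that $U$ is separated from $S$ by a set $Y$ whose size is the rank of $U$, which is at most $2(m+h)k$.
It suffices to show that $P_i$ exists with tails of rank at least $h$ over $U$. We then find it by guessing the light path and $h$ vertices on each tail, applying the disjoint paths algorithm, and shortening the tails.

In each of at least $r/2$ unused pieces from the hypothesis, fix its listed path or cycle $Z$, and let $I_Z$ be the path itself or the shared edge.
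Let $j=2h+4$.
Take at least $r/(10j)$ disjoint subpaths $P$ of $C$, each containing its own $2j+1$ of the $I_Z$.
Among the $2j+1$ members $Z$ belonging to $P$, exclude the $j$ with the earliest first visits by $P$ and the $j$ with the latest last visits.
Choose a remaining $Z$. Reroute $P$ between its first and last vertices in $Z$ along $Z$, using the longer arc if $Z$ is a cycle.
The new path contains a light path, and both of the resulting tails meet $j$ pieces belonging to $P$.

Each vertex lies on at most two of the new paths. As $c'$ is small, some number $g>|Y|$ of them avoid $Y$.
If each of these had a tail of rank less than $h$ over $U$, then the union of these tails would have rank at most $|Y|+hg$.
But it meets $jg$ pieces that are disjointly joined to $S$, so its rank is at least $jg/2=(h+2)g$.
Hence one path avoiding $Y$ has both tails of rank at least $h$ over $U$.
It avoids $U$, since otherwise $Y$ would separate it from $S$.

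\smallskip\noindent\emph{Closing cycles.}
For $i=1,\dots,k$, extend the light path of $P_i$ minimally along one tail until its rank over $M_0$ and the earlier extensions is $m$.
Call the result the \emph{middle} of $P_i$, and from now on let the tails be the two remaining parts.
The union of the middles is separated from $S$ by a set $Y'$ with $|Y'|\le2mk$.
We can choose an independent set with $m$ vertices on each middle, and an independent set $M$ with $\lfloor(h-m)/2\rfloor$ vertices on each tail.

Let $T$ be the forest formed by the tails, and let $J$ be its union with $P_1,\dots,P_k$.
As long as possible, add to $T$ and $J$ a path between two components of $T$ that has no inner vertex in $J$ and whose ends have degree at most $2$ in $J$.
Let $Y''$ consist of $Y'$ and the at most $4k$ vertices of degree $3$ in $J$.
All but $|Y''|$ vertices of $M$ are connected to $S$ in $G-Y''$, and hence not to any middle.
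By maximality of $T$, the set $Y''$ separates such vertices in distinct components of $T$.
If $T$ had $k/2$ or more components, then $k/4$ of them would contain at least $\lfloor(h-m)/2\rfloor-4(2m+4)$ such vertices each. This contradicts $(\dagger)$ for large $h$.

Extend $T$ to a spanning forest of $J$.
More than $k/2$ middles, taken with their two incident edges, have an edge outside this forest.
The sum modulo $2$ of the fundamental cycles of these edges contains those middles. It is a union of disjoint cycles, because $J$ is subcubic.
Apply Lemma~\ref{lem:cycles} to them.
The first weighting spreads weight $1$ evenly on each middle with its two incident edges. The second puts weight $1/m$ on the edge following each of its $m$ chosen vertices.
By $(\dagger)$, the outcome is a single cycle. Its size is $\Omega(k^{1-\gamma})$, which gives both bounds.
\end{proof}

\subsection{Prescribed edges}
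A set $M$ is \emph{$g$-unbreakable} if, for every $Y$ with $|Y|\le g$, some component $\beta(Y)$ of $G-Y$ contains more than half of $M$.
A set is then \emph{thick} if it meets every such $\beta(Y)$.

\begin{lemma}\label{lem:absorb}
Fix $k$. There is $g=g(k)$ with the following property.
Given a $g$-unbreakable set and a thick $F$-cycle $C$ with $|F|\le k$, we can find a set $Y$ with $|Y|\le g$ such that, from any thick cycle $Z$ in $G-Y$, we can find an $F$-cycle of length at least $|Z|/4$.
\end{lemma}
\begin{proof}
Let the \emph{order} of $X$ be the least $|Y|$ with $X\cap\beta(Y)=\emptyset$, or $g+1$ if $X$ is thick.
Order is monotone and subadditive, and a vertex has order at most $1$.
Two sets of order at least $a$ are joined by $a$ disjoint paths.
Let $a_0=3^k((11k)^2+1)$, $a_{i+1}=20ka_i$ and $g=ka_{k+1}$.

For some $i\le k$, no component of $C-F$ has order in $(a_i,a_{i+1}]$. Put $a=a_i$.
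Some component has order more than $20ka$, since $C$ is thick.
Cut each such component into four disjoint subpaths, the two outer ones of order $a$ and the two inner ones of order at least $5ka$.
Let $U$ be the union of the outer subpaths and of all other components.
Choose $Y$ with $|Y|\le2ka$ and $U\cap\beta(Y)=\emptyset$.
Any $Z$ as in the statement lies in $\beta(Y)$.

Let $T$ be the set of the at most $2k$ vertices at which outer subpaths attach to inner ones.
There are $|T|$ disjoint $T$--$Z$ paths in $G-(U\setminus T)$.
Indeed, a smaller set $Y'$ misses some vertex of $T$ together with its inner subpath. Both this subpath and $Z$ meet $\beta(Y\cup Y')$, which avoids $U$.
With $U$ and $F$, these paths form disjoint paths with distinct ends on $Z$.
The ends cut $Z$ into an even number of arcs. Add the longer of the two classes of alternate arcs.
We get at most $k$ disjoint cycles, each of order at least $a$, that contain $F$ and half of the edges of $Z$.

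While there is more than one cycle, cut them into at most $11k$ disjoint paths of $G$ as follows.
First cut each cycle into two arcs having at least a third of its order each. Then delete $F$, and cut further until each path has at most $|Z|/(8k)$ edges of $Z$.
There are more than $(11k)^2$ disjoint paths from one cycle to the union of the others, so two of them join the same two paths.
They merge two cycles, retaining $F$ and at least a third of the order, and losing at most $|Z|/(4k)$ edges of $Z$.
The lemma follows after fewer than $k$ merges.
\end{proof}

A set $M$ is \emph{well-linked} if no separation $(A,B)$ has more than $2|A\cap B|$ vertices of $M$ in each of $A\setminus B$ and $B\setminus A$.
Subsets of well-linked sets are well-linked.
If $M$ is well-linked and $|M|>7|Y|$, then grouping the components of $G-Y$ greedily shows that one of them, the \emph{main component}, contains all but at most $3|Y|$ vertices of $M$.

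A \emph{marked path} is a path with disjoint subpaths called \emph{segments}, each containing one distinguished vertex called its \emph{mark}.
For an integer $\Lambda\ge3$, put $w(\Lambda)=30\Lambda(\Lambda+1)$.

\begin{lemma}\label{lem:marks}
Consider a marked path with $m$ segments, and fix $\Lambda,w,N$.
\begin{itemize}
\item[(a)] Suppose that $m=w(\Lambda)$, the marks are well-linked, each segment has weight $1$, and all other edges have weight $0$.
If $|Y|\le\Lambda$, then we can find a cycle of weight at least $\Lambda$ in $G-Y$.
\item[(b)] Suppose that no $w$ marks are well-linked.
If $R$ contains a mark and $|N(R)|<w$, then we can find disjoint nonadjacent sets $R_1,R_2\subseteq R$ with $|N(R_i)|<w$ whose union omits at least one and at most $w$ of the marks in $R$.
\item[(c)] Suppose that no $w$ marks are well-linked.
For some $c=c(w,N)>0$, we can find $\lfloor cm\rfloor$ disjoint, pairwise nonadjacent sets $R$ with $|N(R)|\le3w$, each containing $N$ whole segments.
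\end{itemize}
\end{lemma}
\begin{proof}
(a) Some subpath avoiding $Y$ contains $27\Lambda$ segments.
As $9\Lambda>3(\Lambda+2)$, no two vertices of $G-Y$ separate its first $9\Lambda$ marks from its last $9\Lambda$ marks. Apply $(*)$.

(b) Delete one mark from $R$ to get $R'$, so that $|N(R')|\le w$.
If a set $Y$ with $|Y|<w$ separates $N(R')$ from the marks in $R'$, let $R_1$ be the union of the components of $G-Y$ that meet these marks, and let $R_2=\emptyset$.
Otherwise, $w$ disjoint paths join $N(R')$ to $w$ marks.
These marks are not well-linked, as witnessed by some $(A,B)$.
Then more than $|A\cap B|$ vertices of $N(R')$ lie in each of $A\setminus B$ and $B\setminus A$.
Take $R_1=R'\setminus B$ and $R_2=R'\setminus A$.

(c) Apply (b) recursively, starting from $V(G)$. The sets containing a mark form a binary tree with at least $m/w$ vertices.
Let $N'=N+5w$. We may assume that $m\ge wN'$.
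Partition the tree into subtrees with between $N'$ and $3N'$ vertices.
At least half of them have at most two subtrees directly below.
For each of these, take its top set and remove $N[R']$ for the top sets $R'$ of the subtrees directly below.
The resulting sets are disjoint and nonadjacent, have at most $3w$ neighbors, and contain at least $N'-2w$ marks each.
At most $3w$ segments meet the neighborhood of such a set.
\end{proof}

\begin{lemma}\label{lem:ladder}
Fix $k$. There is $c>0$ with the following property.
Let $C$ be an $F$-cycle with $|F|\le k$. Let $P$ be a marked path with $m$ segments of length at least $\tau>0$, whose marks are joined to $C$ by disjoint paths.
Then we can find either an $F$-cycle of length at least $c\tau$, or $j\ge\lfloor cm\rfloor$ segments and at most $3j$ vertices isolating them.
\end{lemma}
\begin{proof}
Let $g=g(k)$ and $w=w(5g)$.
If some $w$ marks are well-linked, then they are $g$-unbreakable, and every set joined to them by $5g$ disjoint paths is thick.
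So $C$ is thick. Take $Y$ from Lemma~\ref{lem:absorb}.
Lemma~\ref{lem:marks}(a), with evenly spread weights, gives a cycle in $G-Y$ of length at least $\tau$ that meets $5g$ of their segments. This cycle is thick, and we are done.

Otherwise, apply Lemma~\ref{lem:marks}(c) with a large constant $N$.
It suffices to find, for each resulting set $R$, either the $F$-cycle, or $j\ge1$ segments and at most $3j$ vertices of $N[R]$ that isolate them in cells contained in $R$.

\smallskip\noindent\emph{A linear structure.}
Apply Lemma~\ref{lem:marks}(b) repeatedly, with $4w$ in place of $w$, always keeping the set with more marks.
We get a chain $R\supseteq R_0\supset\dots\supset R_\ell$ with $1\le|N(R_i)|<4w$ and a mark in each $R_i\setminus R_{i+1}$.
Its length tends to infinity with $N$, and the following operations preserve this.

Let $s=\max_i|N(R_i)|$, and divide the chain into long intervals.
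Suppose that for every interval $[a,b]$, fewer than $s$ vertices separate $N(R_a)$ from $N(R_b)$.
Choose them in $N[R_a]\setminus R_b$. After their deletion, the components meeting $R_b$ form a set between $R_b$ and $R_a$ with fewer than $s$ neighbors.
These sets form a new chain with smaller $s$.
So we may assume that $s$ disjoint \emph{tracks} join $N(R_0)$ to $N(R_\ell)$. Each meets every $N(R_i)$ exactly once, in order.

For $a<b$, record which tracks meet $N(R_a)$ and $N(R_b)$ in the same vertex.
Record also which pairs of tracks are joined by a \emph{rung}, a path in $N[R_a]\setminus R_b$ with no inner vertex on a track.
By Ramsey's theorem, we may assume that the record is the same for all $a<b$.
Call the one-vertex tracks \emph{apices}, and remove them from the \emph{slabs} $N[R_i]\setminus R_{i+1}$.
Passing to a subchain, we may assume that no slab contains an end of $F$ or a $C$-neighbor of an apex, and that each $R_i\setminus N[R_{i+1}]$ contains a chosen whole segment.

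Divide the slabs into three thirds.
At most $2s$ vertices bound the middle third. So some subpath $P'$ of $P$ lies in the middle third, avoids these vertices, and contains $j\ge2s+1$ chosen segments.
Let $J$ be the component containing $P'$ of the subgraph induced by all slabs.
If $J$ contains at most two tracks, then these segments are isolated by the $2s$ bounding vertices and two vertices per segment. This is the second outcome.

\smallskip\noindent\emph{Rerouting.}
Assume that $J$ contains at least three tracks.
In every slab, their rungs define the same connected graph on these tracks.
One of the disjoint paths from the marks of $P'$ to $C$ avoids the $2s$ bounding vertices, so $C$ meets $J-N(R_0)-N(R_\ell)$.
Delete this set from $C$, and discard one-vertex components.
What remains is a family of disjoint paths that contain $F$ and end at ends of tracks of $J$. Put a token on each such end.

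In each outer third, advance the tokens along their tracks towards the middle third, extending the paths.
In every second slab, other than the first and last, we may use one rung, either to move a token to an empty track or to join two tokens belonging to different paths.
Two closest tokens belonging to different paths can always be brought together and joined.
So after boundedly many steps, all tokens on each side belong to one path.
If one side has no token, start a new path there consisting of a rung.

Now either there is one path with an end on each side, or there are two paths, each with both ends on its own side.
Accordingly, any one path, or any two disjoint paths, across the middle third of $J$ can be completed to an $F$-cycle, since the tokens can first be moved to any prescribed tracks.
Between any two chosen segments, $P'$ meets some $N(R_i)$.
So $P'$ has a subpath $Q$ that contains a whole segment and has both ends in such sets.
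Apply Lemma~\ref{lem:tokens} to $Q$ and the tracks in the middle third of $J$, with new vertices $x,y$ attached to its two boundaries.
This gives an $F$-cycle of length at least $\tau/(3s)$.
\end{proof}

A \emph{$\Lambda$-site of value $\nu$} consists of a connected vertex set $D$, a set $M$ of $w(\Lambda)$ vertices that is well-linked in $G[D]$, and a list of cycles of $G[D]$ such that
\begin{itemize}
\item each listed cycle has length at least $\nu$ and is joined to $M$ by $\Lambda$ disjoint paths in $G[D]$, and
\item every set of at most $\Lambda$ vertices is avoided by some listed cycle.
\end{itemize}

\begin{lemma}\label{lem:sites}
For every $\gamma\in(0,1)$ there is $\Lambda$ such that, for every $K$, there is $c>0$ with the following property for all large fixed $r$.
Given $r$ disjoint $\Lambda$-sites $(D_i,M_i)$ of value $\nu$, and an $F$-cycle $C$ with $|F|\le K$ that contains every $M_i$, we can find an $F$-cycle of length at least $c\nu r^{1-\gamma}$.
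\end{lemma}
\begin{proof}
Choose one listed cycle in each site, and call the ends on it of its $\Lambda$ paths to $M_i$ \emph{special}.
Let the first weighting spread weight $1$ evenly on each chosen cycle. Let the second put weight $1/\Lambda$ on the edge following each special vertex.
Lemma~\ref{lem:cycles}, applied with $\gamma/2$, gives $k$ cycles of size at least $\sigma=\Omega(1)$ separated by a set $Y$, where
\begin{equation}\label{eq:inv}
|Y|\le\kappa k\qquad\text{and}\qquad k\sigma^{1-\gamma/2}=\Omega(r^{1-\gamma}).
\end{equation}
Here $\kappa\ge4$ and the implicit constants depend only on $\gamma$. We take $\kappa$ large enough that~\eqref{eq:inv} survives one trimming.

Say that a component of $G-Y$ \emph{holds} a site if $|Y\cap D_i|\le\Lambda$ and it contains the main component of $G[D_i]-Y$.
We first show that we are done whenever~\eqref{eq:inv} holds, $\sigma$ is bounded by a constant, and at least $k/2$ components hold a site.
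Then $k\ge K$, as $r$ is large, and $C$ has at most $|Y|+K$ strands in all components together.
So at least $k/4$ components $H$ have at most $k_0=16(\kappa+1)$ strands and hold a site with $|Y\cap D_i|\le k_0$.
Choose $\Lambda>4(k_0+g(k_0))$.
In $H$, the set $M_i\cap H$ is $g(k_0)$-unbreakable, and the strands of $C$ are thick.
Take the set given by Lemma~\ref{lem:absorb} in $H$, and a listed cycle avoiding both this set and $Y$.
This cycle lies in $H$ and is thick.
So we can substitute an $F_H$-cycle of length at least $\nu/4$ in each such $H$, for a total of $\Omega(\nu r^{1-\gamma})$.

At most $4|Y|$ special vertices lie outside the main component of their site, or in a site with $|Y\cap D_i|>\Lambda$.
Each of our $k$ cycles has $\Omega(\Lambda)$ special vertices.
So, for large $\Lambda$, at least $k/2$ components initially hold a site.
We may therefore assume that $\sigma$ is large.
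Forget the second weighting and trim.
We obtain $k$ paths of weight at least $\sigma\ge8\kappa$, isolated by $Y$ and satisfying~\eqref{eq:inv}. We maintain these conditions while decreasing $\sigma$.

Call a site \emph{intact} if it avoids $Y$.
The other sites carry total weight at most $\kappa k$, so three quarters of the paths have weight at least $\sigma/2$ in intact sites.
Their cells hold a site. Thus we are done unless $\sigma\ge32\kappa m^2$, where $m$ is a large constant chosen below.
For at least $k/2$ of these paths, the cell has at most $4(\kappa+K)$ strands.
Cut each of them into $m$ segments having weight at least $\sigma'=\sigma/(4m)$ in intact sites.
Each segment has length at least $\sigma'\nu$ and meets at least $m$ intact sites.
So we can choose the marks in distinct intact sites, which join them disjointly to $C$ inside the cell.

Apply Lemma~\ref{lem:ladder} in these cells one after another, substituting whenever its first outcome occurs.
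Its constant $c_1$ does not depend on $m$.
If the first outcome occurs $k/4$ times, we get length $\Omega(k\sigma\nu)=\Omega(\nu r^{1-\gamma})$.
Otherwise, undo the substitutions.
We have $k'\ge c_1mk/8$ paths of weight at least $\sigma'$, isolated by at most $\kappa k+3k'$ vertices.
For large $m$, this number is at most $\kappa k'$, and $k'\sigma'^{\,1-\gamma/2}\ge k\sigma^{1-\gamma/2}$.
Repeat with these paths.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\epsilon\le1$, and let $\eta=\epsilon/2$ and $\gamma=1/\lceil100/\epsilon\rceil$.
Take $\Lambda$ from Lemma~\ref{lem:sites}. Let $w=w(\Lambda)$, $K=3w$ and $g=g(K)$.
Let $d_1$ be a large constant, and put $c_0=2^{d_1}$ and $r_1=2^{2d_1/\gamma}$.
Implicit constants below depend on $\epsilon$ but not on $d_1$.

Let $G$ be connected, and compute its nodes and hubs.
A \emph{state} $(D,Y,F)$ consists of a node $D$, a set $Y\subseteq D$, and a nonempty set $F$ of new edges with ends in $D\setminus Y$, where $|Y|,|F|\le K$.
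There are polynomially many states.
For each, we store an $F$-cycle of $G_0=G[D\setminus Y]$, if one exists, such that
\begin{equation}\label{eq:goal}
\text{its length is at least }\frac{L}{c_0|D|^\epsilon},
\end{equation}
where $L$ is the maximum length of an $F$-cycle of $G_0$.

This suffices.
Given an edge $f$ on a cycle, let $G$ be its component with $f$ deleted, and use the state $(V(G),\emptyset,\{f\})$.
Constant factors are absorbed by decreasing $\epsilon$ and treating small graphs by brute force.
For longest cycles, try all edges. For longest paths, add a universal vertex.

\smallskip\noindent\emph{The rules.}
We process the states by increasing $|D|$.
A path of $G$ is \emph{known} at a node if it lies on a cycle stored for that node.
A cycle of $G$ is \emph{known} there if it arises from a stored cycle by replacing the new edges by parallel edges of $G$.
For the state $(D,Y,F)$, we store the longest $F$-cycle produced by the following rules. All choices are tried, and attempts that fail are ignored.
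\begin{enumerate}
\item Choose at most $r_1$ disjoint paths of $G_0$, each known at a proper descendant of $D$ or having at most one edge. Find an $F$-cycle containing them.
\item Choose $\nu$ and at most $r_1$ disjoint proper descendants of $D$ avoiding $Y$, with sets $M_i$ that make them $\Lambda$-sites of value $\nu$ using known cycles.
Find an $F$-cycle through all the $M_i$, and apply Lemma~\ref{lem:sites}.
\item Choose the hub $S$ of a node contained in $D$, and $q$ vertices, where $q$ is a constant fixed below.
Find an $F$-cycle through these vertices, and obtain a set $Y'$ from Lemma~\ref{lem:absorb}, applied with $S\setminus Y$.
Choose $\nu$ and $r$, and apply Lemma~\ref{lem:hub} in $G_0-Y'$.
The pieces are either the single vertices, each listing itself, or the proper descendants of one scale that avoid $Y\cup Y'$, listing their known paths and cycles with at least $\nu$ vertices.
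Turn the result into an $F$-cycle by Lemma~\ref{lem:absorb}.
\end{enumerate}
This takes polynomial time.
By toughness, we can fix $q$ so that whenever a set has rank at least $q$ with respect to $S$ in $G_0$, the set $S\setminus Y$ is $g$-unbreakable and the given set is thick.

We prove~\eqref{eq:goal} by induction on $|D|$.
Let $C$ be an $F$-cycle of $G_0$ of length $L$.
By Rule~1, we may assume that $L>c_0|D|^\epsilon$.

\smallskip\noindent\emph{Choosing a scale.}
Choose a node $A\subseteq D$ maximizing $W/|A|^\eta$, where $W$ is the number of edges of $C$ in $G[A]$.
Let $e=\log(|D|/|A|)$.
A node of size at most $|A|/z$ inside $A$ contains at most $Wz^{-\eta}$ of these edges, and
\begin{equation}\label{eq:target}
1<\frac{L}{c_0|D|^\epsilon}\le\frac{2^{-\eta e}\,W}{c_0|A|^\epsilon}.
\end{equation}
Let $d_0=d_1+\lfloor\gamma\eta e/2\rfloor$.
Then $e\le2^{d_0}$, as $d_1$ is large. By~\eqref{eq:target}, $|A|\ge W\ge2^{d_0}|A|^\epsilon$.

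For $i\ge d_0$, let $G_i$ be the subgraph of $G$ induced by the nodes inside $A$ of size at most $|A|/2^i$.
Consider the following flow problem in $G_0$, with unit vertex capacities.
Direct $C$, and let each of its $W$ edges in $G[A]$ supply $\rho_i=2^{i/\gamma}/W$ units at its first vertex. All vertices outside $G_i$ are sinks.
Fix a maximum flow and a minimum cut.
The cut consists of some supplies, which the flow saturates, and a vertex set $Y_i$ with $|Y_i|\le2^{i/\gamma}$.
Call an edge \emph{blocked at $i$} if its supply is not in the cut. Then $Y_i$ meets every path in $G_0$ from its first vertex to a sink.

Every edge is blocked once $\rho_i>1$.
So for some $d\ge d_0$, the set $X$ of edges first blocked at $d$ has size at least $W/d^2$.
We have $2^d\le|A|$, since $d=d_0$ or $\rho_{d-1}\le1$.
Put $y=2^{d/\gamma}$.

\begin{claim}
There are numbers $s\le|A|/2^d$ and $\omega$, and $r$ disjoint \emph{pieces} in $A$ avoiding $Y\cup V(F)$, with
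\[
r\omega\ge2^{-\gamma d}\,W\qquad\text{and}\qquad\omega\ge2^{-\gamma d}\,W/y,
\]
such that one of the following holds.
\begin{itemize}
\item[(i)] $s=\omega=1$, and each piece is the first vertex of an edge of $X$.
\item[(ii)] Each piece is a node of scale $s$, and has a subset with at most $K$ neighbors in the node, at most $K$ strands of $C$, and at least $\omega$ edges of $X$.
\item[(iii)] Each piece is a node of scale $s$ containing at least $\omega$ edges of $X$. With a set $M\subseteq V(C)$ and a list of known cycles, it forms a $\Lambda$-site of value $\omega/(c_0s^\epsilon)$, and every listed cycle shares an edge with $C$.
\end{itemize}
\end{claim}

\noindent\emph{Proof of the claim.}
Let $\beta=\gamma^2/10$ and $N=\lceil y^\beta\rceil$, noting that $y^{10\beta}=2^{\gamma d}$.
The symbols $\tilde O$ and $\tilde\Omega$ hide factors polynomial in $d$.
If $|X|\le yN^4$, then (i) holds, as $|X|\ge2^{\epsilon d}/d^2\ge6K$.
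So assume that $|X|>yN^4$.

Let $Y^*=Y_d\cup Y\cup V(F)$, a set of size at most $2y$.
Every component of $C-Y^*$ with an edge of $X$ lies in $G_d$.
So $G_d$ has $y$ disjoint paths with exactly $\lfloor|X|/(10y)\rfloor$ edges of $X$ each.
Apply Lemma~\ref{lem:paths} in $G_d$, with exponent $\beta$ and equal weights on these edges, and trim.
We obtain $k$ paths, each with at least $h$ edges of $X$, isolated in $G_d$ by a set $B$, where
\begin{equation}\label{eq:round}
|B|=O(k),\qquad k\le yN,\qquad kh=\tilde\Omega(W/N).
\end{equation}
We describe a round that either proves the claim or restores~\eqref{eq:round} with $k$ multiplied by $\tilde\Omega(N)$.
There can be only $O(1)$ rounds.

Call a node in $G_d$ \emph{large} if its size exceeds $|A|y^{-2/\eta}$.
The large nodes fall into $O(d)$ scales, and every other node in $G_d$ has at most $W/y^2$ edges of $X$.
The \emph{owner} of a large node $D'$ is a cell containing the most vertices of its hub.
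A hub vertex of $D'$ lying in any other cell is \emph{foreign}.
By toughness, for every $t$, at most $1000|B\cap D'|/t$ cells other than the owner contain $t^2$ or more hub vertices of $D'$.
Sum this over all large nodes, first with $t$ a large multiple of $d$ and then with $t=1$.
The first sum shows that all but $k/4$ cells have $\tilde O(1)$ foreign vertices in each hub. The second shows that these cells have $\tilde O(k)$ foreign vertices in total.
So at least $k/2$ cells have $\tilde O(1)$ foreign vertices. From now on we consider only these cells.

The path in such a cell has a subpath $P$ with $\tilde\Omega(h)>W/y^2$ edges of $X$ and no foreign vertex.
The smallest node containing $P$ is large and its hub meets $P$, so it is owned by this cell.
Let $D_P$ be the largest node that contains $P$ and is owned by this cell.
These nodes are distinct, and all vertices of $N(D_P)$ in the cell are foreign.
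Keep $\tilde\Omega(k)$ of them that have a common scale $s\le|A|/2^d$, and so are disjoint.
Cut each $P$ into $N$ segments with $\omega=\tilde\Omega(h/N)\ge2$ edges of $X$ each, and mark a vertex of $C$ in each segment.

Any $\tilde\Omega(k)$ of these nodes satisfy the numerical bounds of the claim, since $k\omega=\tilde\Omega(W/N^2)$ and $\omega=\tilde\Omega(W/(yN^3))$.
This remains true after discarding the at most $3K$ nodes that meet $Y\cup V(F)$, because $\omega\le2^{-\eta d}W$.

Suppose that, for half of the nodes, some $w$ marks are well-linked in $G[D_P]$.
Let $Y'\subseteq D_P$ with $|Y'|\le\Lambda$.
By Lemma~\ref{lem:marks}(a), $G[D_P]-Y'$ has a cycle with at least $\Lambda\omega$ edges of $X$, coming from at least $\Lambda$ of the segments of these marks.
Let $F'$ consist of copies of $\Lambda$ such edges, from distinct segments.
The induction hypothesis for $(D_P,Y',F')$ gives a known cycle that avoids $Y'$, contains these edges, and has length at least $\omega/(c_0s^\epsilon)$.
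The segments join it to the marks by $\Lambda$ disjoint paths. Thus (iii) holds.

Otherwise, apply Lemma~\ref{lem:marks}(c) in half of the nodes, and pass to components.
We get $\tilde\Omega(kN)$ connected sets $R$, each containing a chosen segment and having at most $K$ neighbors in its node.
Discard the $O(k)$ sets that meet $B$.
The others lie in their cells, so they are pairwise nonadjacent. Their neighbors in $G_d$ outside their nodes are foreign or belong to $B$.
If $k<y$, then the union of their neighborhoods in $G_d$ isolates the chosen segments, and we start the next round with these segments.

If $k\ge y$, discard also the sets containing a vertex that is foreign, lies in $B\cup Y^*$, or is adjacent on $C$ to a vertex of one of these kinds.
Only $\tilde O(k)$ sets are discarded, so $\tilde\Omega(k)$ nodes retain a set $R$.
Since $R$ is connected, avoids $Y^*$ and contains an edge blocked at $d$, its neighbors in $G_0$ outside $G_d$ belong to $Y_d$.
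Hence $C$ leaves $R$ only through the at most $K$ neighbors of $R$ in its node, and (ii) holds.
This proves the claim.

\smallskip\noindent\emph{Collecting the pieces.}
Let $z=|A|/s\ge2^d$ and $\nu=\lceil\omega/(Kc_0s^\epsilon)\rceil$.
We have $r\le2z$ and $\omega\le Wz^{-\eta}$; in case (i), the latter holds because $W\ge|A|^\epsilon$.
Hence
\[
r\ge z^{\eta-\gamma},\qquad W/\omega\le z^2,\qquad r\nu\ge z^{\epsilon-\gamma}\,\frac{W}{Kc_0|A|^\epsilon}.
\]
As $z\ge2^{d_1}$ is large, by~\eqref{eq:target} it suffices to show that some rule produces length
\begin{equation}\label{eq:enough}
\Omega(2^{-\eta e}z^{-4\gamma}\,r\nu).
\end{equation}

In case (ii), for each piece $D'$ with its subset $R$, substitute into $C$ the cycle stored for $(D',N(R)\cap D',F_R)$.
That cycle lies in $R$, and by induction one of its at most $K$ strands has at least $\nu$ vertices.
So in cases (i) and (ii), we may assume that each piece contains a known or one-vertex path that lies on $C$ and has at least $\nu$ vertices.

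First suppose that $W/\omega\le2^{2d_0/\gamma}$.
Then $r\le W/\omega\le2^{\eta e}r_1$. Keep $\min(r,r_1)\ge2^{-\eta e}r$ pieces.
Rule~1 in cases (i) and (ii), and Rule~2 in case (iii), give~\eqref{eq:enough}.

Next, suppose that $W/\omega>2^{2d_0/\gamma}$.
Then $d>d_0$, since $W/\omega\le2^{\gamma d}y$.
Let $i=\min(d-1,\lceil\gamma\log(W/\omega)\rceil)$.
Then $d_0\le i<d$, $2^i\le2z^{2\gamma}$ and $\rho_i\omega=\Omega(z^{-\gamma})$.
No edge of $X$ is blocked at $i$, so in the flow for $i$ every piece sends at least $\rho_i\omega$ units.
By integrality of flows, $G_0$ has $\Omega(z^{-\gamma}r)$ disjoint paths from distinct pieces to sinks.

The first sink on such a path lies in the hub of one of the at most $e$ proper ancestors of $A$ inside $D$, or of one of the at most $2^{i+1}$ nodes inside $A$ of size more than $|A|/2^i$.
So a single hub $S$ is joined by disjoint paths to $r'=\Omega(z^{-3\gamma}r)$ pieces, and $r'$ is large.
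Since $C$ meets all these connected pieces, it has rank at least $r'/2\ge q$ with respect to $S$.

Consider Rule~3 for $S$ and $q$ independent vertices of $C$.
It finds a thick $F$-cycle and a set $Y'$ with $|Y'|\le g$.
The graph $C-F-Y'$ is a union of at most $K+g$ paths, and all but $2g$ of the $r'$ pieces avoid $Y'$ together with their paths to $S$.
Lemma~\ref{lem:hub} therefore finds a thick cycle in $G_0-Y'$ of length $\Omega(\nu r'^{\,1-\gamma})=\Omega(z^{-4\gamma}r\nu)$.
Lemma~\ref{lem:absorb} turns it into an $F$-cycle satisfying~\eqref{eq:enough}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHK} S.~Arora, E.~Hazan, and S.~Kale.
The multiplicative weights update method: a meta-algorithm and applications.
\emph{Theory Comput.}, 8:121--164, 2012.

\bibitem{BHK} A.~Björklund, T.~Husfeldt, and S.~Khanna.
Approximating longest directed paths and cycles.
In \emph{Proc.\ ICALP}, 2004.

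\bibitem{BL} J.~A. Bondy and S.~C. Locke.
Relative lengths of paths and cycles in 3-connected graphs.
\emph{Discrete Math.}, 33:111--122, 1981.

\bibitem{BJMMSS} M.~Briański, G.~Joret, K.~Majewski, P.~Micek, M.~T. Seweryn, and R.~Sharma.
Treedepth vs circumference.
\emph{Combinatorica}, 43:659--664, 2023.

\bibitem{FM} T.~Feder and R.~Motwani.
Finding large cycles in Hamiltonian graphs.
\emph{Discrete Appl.\ Math.}, 158:882--893, 2010.

\bibitem{FGSS} F.~V. Fomin, P.~A. Golovach, D.~Sagunov, and K.~Simonov.
Approximating long cycle above Dirac's guarantee.
arXiv:2305.02011, 2023.

\bibitem{G} H.~N. Gabow.
Finding paths and cycles of superpolylogarithmic length.
\emph{SIAM J.\ Comput.}, 36:1648--1671, 2007.

\bibitem{GN} H.~N. Gabow and S.~Nie.
Finding long paths, cycles and circuits.
In \emph{Proc.\ ISAAC}, 2008.

\bibitem{GVY} N.~Garg, V.~V. Vazirani, and M.~Yannakakis.
Multiway cuts in node weighted graphs.
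\emph{J.\ Algorithms}, 50:49--61, 2004.

\bibitem{KMR} D.~Karger, R.~Motwani, and G.~D.~S. Ramkumar.
On approximating the longest path in a graph.
\emph{Algorithmica}, 18:82--98, 1997.

\bibitem{Lov} L.~Lovász.
Matroid matching and some applications.
\emph{J.\ Combin.\ Theory Ser.\ B}, 28:208--236, 1980.

\bibitem{MZ} J.~Ma and Z.~Zhao.
Linear circumference in vertex-transitive graphs.
arXiv:2610.02053, 2026.

\bibitem{Mad} W.~Mader.
Über die Maximalzahl kreuzungsfreier $H$-Wege.
\emph{Arch.\ Math.}, 31:387--402, 1978.

\bibitem{RS} N.~Robertson and P.~D. Seymour.
Graph minors.\ XIII.\ The disjoint paths problem.
\emph{J.\ Combin.\ Theory Ser.\ B}, 63:65--110, 1995.

\end{thebibliography}

\end{document}
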